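# The maximum number of equilateral triangles, squares and isosceles right triangles in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the maximum number of equilateral triangles spanned by $n$ points in the plane is $\left(\frac13-\frac{\sqrt3}{4\pi}\right)n^2-\frac n3+O(n^{5/6})$. This settles asymptotically a 1975 problem of Erdős and Purdy and proves a conjecture of Ábrego and Fernández-Merchant. We prove the analogous formulas for squares and regular hexagons, and describe the extremal sets in all three cases. We also determine the sharp constant $0.433064\ldots$ for isosceles right triangles.

## 1. Introduction

Green and Sisask [GS] determined the maximum number of three-term progressions in a set of $n$ integers. Benjamini and Gilboa [BG] extended this to other geometries and, viewing a progression as a degenerate triangle, asked about other triangles. The basic case is an older question of Erdős and Purdy [EP]: how many equilateral triangles, or similar copies of another pattern, can $n$ points in the plane span?

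Let $P_m(A)$ be the number of regular $m$-gons with vertices in a finite set $A\subset\mathbb C$, and $I(A)$ the number of isosceles right triangles. Let $P_m(n)$ and $I(n)$ be the maxima over $|A|=n$. The best previous bounds on the coefficient of $n^2$ were as follows.

| | lower bound | upper bound |
|---|---|---|
| $P_3(n)$ | $\frac13-\frac{\sqrt3}{4\pi}=0.1955\ldots$ [AF] | $2/9$ [AFKK] |
| $P_4(n)$ | $\frac14-\frac1{2\pi}=0.0908\ldots$ (OEIS A051602, see [Ku]) | $1/8$ [Ku] |
| $I(n)$ | $0.433064\ldots$ [AFR] | $2/3$ [AFR] |

The first lower bound, given by the lattice points in a disc, was conjectured in [AF] to be sharp. To our knowledge, the limiting coefficient was not even known to exist for any non-collinear pattern; see [AFR, Ku]. We show that all three lower bounds are sharp.

**Theorem 1.** For $m\in\{3,4,6\}$,
$$P_m(n)=\Big(\frac1m-\frac{\sin(2\pi/m)}{2\pi}\Big)n^2-\frac nm+O(n^{5/6}).$$

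An *$m$-grid* is a similar copy of the triangular lattice if $m=3$, and of the square lattice if $m=4$. If $m=6$, it is a similar copy of either the triangular lattice or the vertex set of the regular hexagonal tiling.

**Theorem 2.** Let $m\in\{3,4,6\}$ and $|A|=n\to\infty$.

(a) If $P_m(A)\ge P_m(n)-o(n^2)$, then $A$ differs in $o(n)$ points from the intersection of an $m$-grid with a disc.

(b) If $P_m(A)=P_m(n)$ and $n$ is large, then $A$ lies in an $m$-grid and differs in $O(n^{1/3})$ points from the intersection of that grid with a disc.

**Theorem 3.** For $0\le u\le4$ let $\lambda(u)=1+\frac2\pi(u-1)\arccos\frac{\sqrt u}2-\frac{u+2}{4\pi}\sqrt{u(4-u)}$. Then $I(n)=(\gamma+o(1))n^2$, where
$$\gamma=\max_{0\le t\le 1/2}\frac{\lambda(2)(1+t^2)+\lambda(2t)+t^2}{2(1+t)^2}=0.433064\ldots.$$

**Method.** We split $A$ into additively structured pieces, in the spirit of [AEF, GS]. We then pass from each piece to a continuous model, as in work on sums of dilates [KP, CL]. In that model we retain only the fact that two vertices determine the pattern. The key point, Proposition 5, is that this weak information still gives the sharp constant of the classical rearrangement inequality. Isosceles right triangles require in addition an optimization over the tree of residue classes modulo powers of $1+i$. The lower-order terms come from a discrete version of Christ's second variation argument [Ch].

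## 2. Polygons in a disc

Fix $m\in\{3,4,6\}$ and put
$$\theta=\frac{2\pi}m,\quad \xi=e^{i\theta/2},\quad \zeta=\xi^2,\quad \eta=1+\zeta,\quad R=\mathbb Z[\zeta],\quad c=1-\frac{\sin\theta}{\theta}.$$
Thus $R$ is the ring of Gaussian or Eisenstein integers. For $m=3,4,6$ we have $\eta^2/\zeta=|\eta|^2=1,2,3$ and $c=0.586\ldots,\ 0.363\ldots,\ 0.173\ldots$. In each case $c>1/m$.

In an $R$-module, let $\rho_a(b)=\eta a-\zeta b=b+\eta(a-b)$. In $\mathbb C$ this is a rotation about $a$. A *polygon* is a sequence $(a_j)_{j\in\mathbb Z/m}$ with $a_{j+1}=\rho_{a_j}(a_{j-1})$ for all $j$. Equivalently,
$$a_j=a_0+q_j(a_1-a_0),\qquad q_j=1+\zeta+\dots+\zeta^{j-1}.$$
We integrate over polygons with respect to $da_0\,da_1$, which is invariant under cyclic relabelling.

The polygons in $\mathbb C$ are the sequences $a_j=w+\zeta^jv$. So the number of polygons in a finite set $A$ is
$$T(A)=mP_m(A)+|A|.$$

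Let $\mathbb D$ be the closed unit disc. We use two elementary facts.

**(G1)** Since $|a_j|^2=|w|^2+|v|^2+2\operatorname{Re}(\bar wv\zeta^j)$, the vertices outside $\mathbb D$ are consecutive. Unless $vw=0$, the maximum of $|a_j|$ is attained only at one vertex or at two adjacent vertices.

**(G2)** If $a_0=1$ and $a_1=e^{i\alpha}$, then for $2\le j<m$,
$$|a_j|^2-1=4|q_jq_{j-1}|\sin\frac\alpha2\,\sin\frac{\alpha-\theta}2.$$
So the other vertices are strictly inside $\mathbb D$ if $0<\alpha<\theta$, and outside if $\theta<\alpha<2\pi$.

Define the normalized area of a lens by
$$\ell(u)=\frac1\pi|\mathbb D\cap(\mathbb D+\sqrt u)|=\frac2\pi\arccos\frac{\sqrt u}2-\frac{\sqrt{u(4-u)}}{2\pi}\qquad(0\le u\le4),$$
with $\ell(u)=0$ for $u\ge 4$. Let $\pi\kappa(t)$ be the area of $\{d:\ t+q_jd\in\mathbb D \text{ for } 1\le j<m\}$. By Brunn's theorem on sections of a symmetric convex body, $\kappa$ is nonincreasing for $t\geq0$. It is $C^1$ near $1$, being the area of an intersection of distinct discs that translate linearly with $t$.

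For $t>1$, (G1) shows that the conditions for $j=1,m-1$ imply the others. Hence $\kappa(t)=\ell(|\eta|^2t^2)$ there, and
$$\kappa(1)=\frac{2c}m,\qquad \kappa'(1)=-\frac{2\sin\theta}\pi. \tag{1}$$

Let $\Lambda(E_0,\dots,E_{m-1})$ be the measure of the set of polygons with $a_j\in E_j$ for all $j$. Let $V(t_0,\dots,t_{m-1})$ be its value for discs of areas $t_j$ centred at $0$. Integrating over the farthest vertex gives $\Lambda(\mathbb D,\dots,\mathbb D)=m\int_{\mathbb D}\pi\kappa(1)|x|^2dx=c\pi^2$. Thus $V(t,\dots,t)=ct^2$, and lattice points in a disc give $P_m(n)\ge(c/m-o(1))n^2$.

We use the following known result.

**Theorem R.** For measurable sets of finite area, $\Lambda(E_0,\dots,E_{m-1})\le V(|E_0|,\dots,|E_{m-1}|)$. If equality holds and the areas are equal and positive, then up to null sets $E_j=z_j+\xi^j\mathcal E$, where $(z_j)$ is a polygon and $\mathcal E$ is an ellipse centred at $0$.

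Indeed, $\xi^{-j}a_j=u_1\cos\frac{j\pi}m+u_2\sin\frac{j\pi}m$ with $u_1=v+w$ and $u_2=i(v-w)$. These forms have real coefficients, so the inequality is that of Rogers and Brascamp–Lieb–Luttinger [BLL]. The equality case is due to Burchard [Bu] for $m=3$, and to Christ and O'Neill [CO, Theorem 1.1] in general. Their nondegeneracy and strict admissibility hypotheses hold because the corresponding strips in $\mathbb R^2$ cut out a regular $2m$-gon: each strip contributes a side, and the sections parallel to that side shrink at a nonzero rate there. The equality case is not needed for the leading constants in Theorems 1 and 3.

**Lemma 4.** We have $V(t_0,\dots,t_{m-1})\le c\prod_j t_j^{2/m}$. If $m$ is even and $x\ne y$ are positive, then $V(x,y,\dots,x,y)<cxy$.

*Proof.* The number $V(t)$ is the volume of the unit ball of the complex norm $\max_j|a_j|\sqrt{\pi/t_j}$ on $\mathbb C^2$. Cordero-Erausquin [CE] proved that the volume of the unit ball is log-concave under complex interpolation of norms; see also [Ro]. Interpolating the linear functionals $a_j$ shows that the interpolant of the balls for $t$ and $t'$ at parameter $s$ lies in the ball for $(t_j^{1-s}t_j'^{\,s})_j$. So $\log V$ is concave in $(\log t_j)_j$. Averaging over cyclic shifts gives the inequality.

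For even $m$, abbreviate $V(x,y,\dots,x,y)$ to $V(x,y)$. If strictness fails, then by concavity $V(x,1)=V(1,x)=cx$ for all $x>1$ close to $1$. Hence
$$V(x,x)-V(x,1)-V(1,x)+V(1,1)=c(x-1)^2.$$
The left side measures the polygons in the larger disc that have both an even and an odd vertex in the annulus between the two discs. By (G2), those with exactly $a_j,a_{j+1}$ in the annulus have measure $(1/m+o(1))(x-1)^2$ as $x\downarrow1$. These $m$ families are disjoint, so $c\ge1$, a contradiction. ∎

## 3. A rearrangement inequality for densities

**Proposition 5.** Let $f_0,\dots,f_{m-1}\ge0$ be bounded, compactly supported Borel functions on $\mathbb C$ with integrals $t_j$. Put
$$\Psi=\int\min_{i\ne j}f_i(a_i)f_j(a_j)\,da_0\,da_1 .$$

(a) We have $\Psi\le c\prod t_j^{2/m}$. If $m=3$, then moreover $\Psi\le V(t_0,t_1,t_2)$.

(b) Suppose $\Psi=c\prod t_j^{2/m}$ and $t_j=t_{j+2}>0$ for all $j\in\mathbb Z/m$. Then $f_j=\beta\,1_{z_j+\xi^j\mathcal E}$ almost everywhere, with $\beta>0$ and $(z_j),\mathcal E$ as in Theorem R.

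*Proof for even $m$.* Put $E_j(s)=\{f_j>s\}$. By Theorem R, Lemma 4 and Hölder's inequality,
$$\begin{aligned}
\Psi&\le\int\min_{j\text{ even}}f_j(a_j)\cdot\min_{j\text{ odd}}f_j(a_j)
=\int_0^\infty\!\!\int_0^\infty\Lambda\big(E_0(s),E_1(s'),E_2(s),\dots\big)\,ds\,ds'\\
&\le c\int_0^\infty\prod_{j\text{ even}}|E_j(s)|^{2/m}ds\int_0^\infty\prod_{j\text{ odd}}|E_j(s')|^{2/m}ds'\le c\prod_j t_j^{2/m}.
\end{aligned}$$
In case (b), equality in Hölder's inequality shows that $|E_j(s)|$ depends on $j$ only through its parity. By Lemma 4, $|E_0(s)|=|E_1(s')|$ for almost all $(s,s')$ for which both are positive. Hence $f_j=\beta_j1_{E_j}$, with all $|E_j|$ equal and $\beta_j=\beta_{j+2}$. Equality in the first step forces $\beta_0=\beta_1$, and Theorem R finishes the proof.

*Proof for $m=3$.* First let $h_0,h_1,h_2\geq0$ be integrable on $\mathbb R$ with integrals $\tau_j$. We claim that
$$\int_{y_0+y_1+y_2=0}\min_{i\ne j}h_i(y_i)h_j(y_j)\,dy_0\,dy_1\le\big|\{(y_0,y_1):|y_j|\le\tau_j/2\text{ for }j=0,1,2\}\big|. \tag{2}$$
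Assume $\tau_2$ is largest and put $s=\max(0,\tau_0+\tau_1-\tau_2)/2$. The right side equals
$$\tau_0\tau_1-s^2=(\tau_0-s)(\tau_1-s)+s\tau_2.$$
Let $U=\min\big(\int_{-\infty}^{y_0}h_0,\int_{y_1}^\infty h_1\big)$. On $\{U>s\}$, bound the integrand by $h_0h_1$; this contributes $(\tau_0-s)(\tau_1-s)$. For fixed $y_2$, the function $U$ is nonnegative, nondecreasing and absolutely continuous in $y_0$, with derivative at least $\min(h_0(y_0),h_1(y_1))$. The integrand is therefore at most $h_2(y_2)\,\partial U/\partial y_0$, so $\{U\le s\}$ contributes at most $s\tau_2$. This proves (2).

In the coordinates $x_j=\zeta^ja_j$, polygons are the solutions of $x_0+x_1+x_2=0$. Write $g_j(x_j)=f_j(a_j)$, choose orthonormal coordinates $(p,y)$ in the plane, and put
$$F_j(p)=\int g_j(p,y)\,dy,\qquad E_j=\{(p,y):|y|\le F_j(p)/2\}.$$
Then $|E_j|=t_j$. Apply (2) for each solution of $p_0+p_1+p_2=0$. It shows that $\Psi$ is at most the measure of the set of solutions with $x_j\in E_j$. Theorem R and Lemma 4 now give (a).

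In case (b), the $E_j$ are translates of one ellipse, with centres summing to zero. So the $F_j/t_j$ are semicircle densities with a common variance and with means summing to zero. This holds in every direction. Thus $g_j/t_j$ has the same one-dimensional marginals as the uniform distribution on the ellipse with the same mean and covariance. By the Cramér–Wold theorem it equals that distribution. The three covariances agree and the means sum to zero. Since $\zeta^{-1}=-\xi$, this gives (b). ∎

## 4. Structured sets

From now on sets depend on $n$, and we pass to subsequences freely. This is legitimate because each asymptotic assertion need only be proved along some subsequence of any given subsequence.

For $X,Y\subset\mathbb C$ of size $\asymp n$, write $X\sim Y$ if $|X+Y|=O(n)$. We use three standard results [TV], in which the constants in the conclusions depend only on those in the hypotheses.

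- *Plünnecke–Ruzsa.* The relation $\sim$ is symmetric and transitive. If $X\sim Y$ and $X\sim Z$, then $X\sim Y+Z$, $X\sim Y\cup Z$, and $X\sim qY$ for each fixed rational $q\neq0$.
- *Balog–Szemerédi–Gowers (BSG).* If $x+y$ lies in a set of size $O(n)$ for $\gg n^2$ pairs $(x,y)\in X\times Y$, then $X'\sim Y'$ for some $X'\subset X$, $Y'\subset Y$ of size $\gg n$. In particular $X'\sim X'$. If also $X\sim X$ and $Y\sim Y$, then $X\sim Y$.
- *Freiman.* If $X\sim X$, then $X$ lies in a generalized arithmetic progression of bounded rank and size $O(n)$.

Call $X$ *structured* if $X\sim\zeta X$. A *corner* is a triple $(a_{-1},a_0,a_1)$ of consecutive vertices of a polygon, that is, a solution of $\zeta a_{-1}-\eta a_0+a_1=0$.

**Lemma 6.** Let $X$ be structured. Along a subsequence there are fixed $1\le s\le d$, an $R$-linear map $\phi:R^d\to\mathbb C$, and a set $\tilde X\subset\{x\in R^d:|x_i|\ll N_i\}$ such that:

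- $\phi$ maps $\tilde X$ bijectively to $X$, and its corners bijectively to those of $X$;
- $N_1,\dots,N_s\to\infty$, the other $N_i$ are bounded, and $(N_1\cdots N_s)^2\asymp n$.

*Proof.* By Freiman's theorem, $X$ lies in a progression $Q=\{\sum_{i\le d}x_iv_i:x_i\in\mathbb Z,\ |x_i|\le L_i\}$ of size $O(n)$, with $d$ bounded and $L_i\geq1$. We have $Q\sim X\sim\zeta X\sim\zeta Q$. Put $\phi(x)=\sum x_iv_i$, $\|x\|^2=\sum|x_i|^2/L_i^2$ and $\mathcal B_t=\{x\in R^d:\|x\|\le t\}$. The set $\phi(\mathcal B_t)$ is covered by $O_t(1)$ translates of $Q+\zeta Q$. Hence
$$X\subset\phi(\mathcal B_C)\text{ for some constant }C,\qquad |\phi(\mathcal B_t)|=O_t(n)\text{ for every fixed }t. \tag{3}$$

Among all subsequences, $R$-linear maps and Hermitian norms satisfying (3), take one with $d$ minimal. Suppose that along a subsequence $\ker\phi$ contains a nonzero $w$ of bounded norm. Dividing by the gcd of its coordinates, we may assume $w$ is primitive. Then $R^d/Rw\cong R^{d-1}$, and a class of norm at most $t$ in $\mathbb C^d/\mathbb Cw$ has a representative in $\mathcal B_{t+\|w\|}$. So (3) holds in rank $d-1$, a contradiction. Thus $\phi$ is eventually injective on each $\mathcal B_t$. Take $\tilde X=\mathcal B_C\cap\phi^{-1}(X)$. Corners lift by injectivity on $\mathcal B_{4C}$.

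Next, $R^d$ has a basis with $\|\sum x_ie_i\|\asymp_d\max|x_i|\,\|e_i\|$. To see this, let $e_1$ be a shortest nonzero vector, and by induction take such a basis $(\bar e_i)_{i\geq2}$ of $R^d/Re_1$. Lift $\bar e_i$ to a vector $e_i$ whose component along $e_1$ has norm at most $\|e_1\|/\sqrt2\le\|e_i\|/\sqrt2$. Then $\|e_i\|\le\sqrt2\|\bar e_i\|$, which gives $|x_i|\|e_i\|\ll\|x\|$ for $i\ge2$. The triangle inequality gives the rest.

Use this basis and put $N_i=1/\|e_i\|$. Pass to a subsequence on which each $N_i$ is bounded or tends to infinity, and reorder. Then $(N_1\cdots N_s)^2\asymp|\mathcal B_C|\asymp n$. ∎

**The limit of a structured set.** Identify $X$ with $\tilde X$. Let $\hat R$ be the profinite completion of $R$, and define an $R$-linear map
$$\iota:R^d\to G=(\mathbb C\times\hat R)^s\times R^{d-s},\qquad \iota(x)=\big((x_i/N_i,\,x_i)_{i\le s},\,(x_i)_{i>s}\big).$$
Give each point $\iota(x)$ mass $\omega=(N_1\cdots N_s)^{-2}$. These measures converge vaguely to a Haar measure on $G$, which we fix. Along a subsequence, their restrictions to $\iota(X)$ converge weakly to a nonzero measure $\mu$ with compactly supported density $0\le f\le1$. Giving mass $\omega^2$ to each polygon in $\iota(X)$, we likewise obtain a limit measure $\nu$ on polygons in $G$. Their total masses satisfy $T(X)/|X|^2\to\|\nu\|/\|\mu\|^2$.

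Two vertices determine a polygon, so for $i\neq j$ the $(a_i,a_j)$-marginal of $\nu$ is at most $\mu\otimes\mu$. Multiplication by a nonzero $q\in R$ is injective on $G$ and preserves the measure of sets, since it scales measure by $|q|^2$ on $\mathbb C$ and by $|q|^{-2}$ on $\hat R$. As $a_j-a_i=q_{j-i}(a_{i+1}-a_i)$, the same holds for the map $(a_0,a_1)\mapsto(a_i,a_j)$. Hence $\nu$ has density at most $\min_{i\ne j}f(a_i)f(a_j)$.

Write $G=\mathbb C\times H$, with Lebesgue measure on the first factor, and put $F(h)=\int f(z,h)\,dz$. Apply Proposition 5 over each polygon $(h_j)$ in $H$, and then the AM–GM inequality:
$$\|\nu\|\le c\int\prod_jF(h_j)^{2/m}\le\frac cm\sum_j\int F(h_j)F(h_{j+1})=c\|\mu\|^2. \tag{4}$$
Thus $T(X)\le(c+o(1))|X|^2$ for structured $X$.

## 5. Arbitrary sets

**Lemma 7.** Let $|A|=n$ and $\varepsilon>0$. Along a subsequence there are a fixed $k$, disjoint sets $X_1,\dots,X_k\subset A$, and an injective partial map $\sigma$ of $\{1,\dots,k\}$ such that:

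1. all but $(\varepsilon+o(1))n^2$ corners of $A$ lie in some $X_i\times X_{\sigma(i)}\times X_{\sigma^2(i)}$;
2. if $\sigma(i)=i$, then $X_i$ is structured;
3. every other orbit of $\sigma$ can be labelled by distinct residues modulo $m$ so that $\sigma$ adds $1$.

*Proof.* Start with $Z=A$. While more than $\varepsilon n^2$ corners of $A$ meet $Z$, BSG lets us remove from $Z$ a subset of size $\gg_\varepsilon n$ with doubling $O_\varepsilon(1)$. This stops after boundedly many steps. Pass to a subsequence and merge equivalent subsets. We obtain sets $X_i\sim X_i$ such that $|X_i+X_j|/n\to\infty$ for $i\ne j$, and each ratio $|\eta X_i+X_j|/n$ is bounded or tends to infinity. Put $\sigma(i)=j$ if $X_j\sim\eta X_i$. By transitivity, $\sigma$ is well defined and injective.

Suppose $X_i\times X_j\times X_l$ contains $\gg n^2$ corners along a subsequence. Then BSG gives $\zeta X_i\sim\eta X_j\sim X_l$. Since $\eta^2/\zeta$ is rational, $j=\sigma(i)$ and $l=\sigma(j)$. This proves the first assertion. The second follows from $X_i\sim\eta^2X_i\sim\zeta X_i$.

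Since $\eta^m$ is rational, $\sigma^m(i)=i$ whenever it is defined. Suppose $\sigma^l(i)=i$ with $0<l<m$. As $\eta^l$ is not real, $\eta=p+q\eta^l$ for some rationals $p,q$. Then $\eta X_i\subset pX_i+q\eta^lX_i$, so $\eta X_i\sim X_i$ and $\sigma(i)=i$. This proves the third assertion. ∎

Consider an orbit of the third kind. Let its parts have sizes $n_j$, $j\in\mathbb Z/m$, with $n_j=0$ for missing labels, and let $y=\sum n_j$. The number of polygons that follow $\sigma$ around it is at most $m\min_jn_jn_{j+1}\le y^2/m$. Writing $y_o$ for the number of points in an orbit $o$, we obtain from (4)
$$T(A)\le c\sum_{o\text{ fixed}}y_o^2+\frac1m\sum_{o\text{ not fixed}}y_o^2+(m\varepsilon+o(1))n^2. \tag{5}$$
Since $c>1/m$ and $\varepsilon$ is arbitrary, every $n$-point set satisfies
$$T(A)\le(c+o(1))n^2. \tag{6}$$
This establishes the leading term in Theorem 1.

## 6. Isosceles right triangles

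In this section $m=4$, so $\eta=1+i$ and the nonconstant corners correspond bijectively to isosceles right triangles. Write $V_3$ for the function $V$ belonging to $m=3$. If $D_t$ is the centred disc of area $t$, then
$$V_3(y,a,b)=\int_{D_y}|D_a\cap(D_b+z)|\,dz,\qquad V_3(u,1,1)=\int_0^u\ell=\lambda(u),$$
where $\lambda(u)=1$ for $u\ge4$.

In the infinite rooted binary tree, let $w0,w1$ be the children of a node $w$, let $w'$ be its sibling, and let $\varnothing$ be the root.

**Lemma 8.** If $x_w\ge0$ and $x_w=x_{w0}+x_{w1}$ for all $w$, then
$$\sum_{w\ne\varnothing}2V_3(x_{w'},x_{w0},x_{w1})\le\gamma x_\varnothing^2.$$

*Proof.* Put $k(u)=\lambda(u)/u$ and
$$g(y,x)=2V_3(y,x/2,x/2)=xy\,k(2y/x),\qquad b(x,y)=g(x,y)+g(y,x)-\lambda(2)xy.$$
Write $b(t)=b(1,t)$ and $b^*=\max_{0\le t\le1/2}b(t)/(1+t)^2$, so that $\gamma=\lambda(2)/2+b^*$.

*Bounds on $b$.* On $(0,4)$ we have $\ell'(u)=-\frac1{2\pi}\sqrt{4/u-1}$. So $\ell$ and $k$ are convex, and $k(u)\ge1-\frac{4\sqrt u}{3\pi}$. Also $k(0)=1$, $\lambda(1)=0.586\ldots$ and $\lambda(2)=\frac32-\frac2\pi=0.863\ldots$. For $t\le1/2$,
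$$b(t)=t\big(k(2t)+t/2-\lambda(2)\big). \tag{7}$$
The bracket is convex, less than $0.14$ at $t=0$, and negative at $t=1/2$. Hence $b(t)\le0.14\,t(1-2t)$. Since $12t(1-2t)\le(1+t)^2$, we get $0\le b^*<0.012$.

For $1/2<t\le1$, differentiating $b(t)=\frac12\lambda(2t)+\frac{t^2}2\lambda(2/t)-\lambda(2)t$ gives
$$\pi b'''(t)=t^{-3/2}(2-t)^{-1/2}-t^{-2}(2t-1)^{-1/2}\le0.$$
So $b'$ is concave. As $b'(1)=0$, the set $\{b'\geq0\}$ is an interval ending at $1$. Therefore $b\le\max(b(1/2),b(1))=0$ on $[1/2,1]$.

Call $w$ *balanced* if both its children have mass at least $x_w/3$. We have shown that
$$b(x_{w0},x_{w1})\le b^*x_w^2\ \text{ always},\qquad b(x_{w0},x_{w1})\le0\ \text{ if $w$ is balanced}. \tag{8}$$

*The loss from an uneven split.* Put $L_w=g(x_{w'},x_w)-2V_3(x_{w'},x_{w0},x_{w1})$. The Minkowski average of a lens with radii $r_0,r_1$ and its mirror image lies in the lens with the same centres and both radii $\sqrt{(r_0^2+r_1^2)/2}$. By the Brunn–Minkowski inequality, $L_w$ is therefore a nonnegative, nondecreasing function of $y=x_{w'}$.

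Suppose $w$ is unbalanced, and normalize $x_w=1$. Then $V_3(y,x_{w0},x_{w1})\le y/3$, so $L_w\ge y(k(2y)-2/3)$. For $y\le1/8$ this is at least $b(y)$, by (7). At $y=1/8$ it is at least $\frac18(\frac13-\frac2{3\pi})>0.015>b^*$. Hence, for unbalanced $w$,
$$L_w\ge b(x_w,x_{w'})\ \text{ if }x_{w'}\le x_w/8,\qquad L_w\ge b^*x_w^2\ \text{ if }x_{w'}\ge x_w/8. \tag{9}$$

*Induction.* It suffices to bound finite partial sums, so we may assume that all sufficiently deep nodes split evenly. Put $E_w=0$ at those nodes, and define recursively
$$E_w=b(x_{w0},x_{w1})+(E_{w0}-L_{w0})+(E_{w1}-L_{w1}).$$
Since $\sum_w2x_{w0}x_{w1}=x_\varnothing^2$, the sum in the lemma equals $\frac12\lambda(2)x_\varnothing^2+E_\varnothing$. We prove by upward induction that $E_w\le b^*x_w^2$, and that $E_w\le0$ if $w$ is balanced.

By induction and (9), a child $v$ of $w$ has $E_v-L_v\le0$ if it is balanced or if $x_{v'}\ge x_v/8$. If this covers both children, (8) finishes the step. Otherwise some child $v$ is unbalanced and $x_{v'}<x_v/8$. Then $w$ is unbalanced, $E_{v'}-L_{v'}\le0$, and $L_v\ge b(x_v,x_{v'})$. Hence $E_w\le E_v\le b^*x_w^2$. ∎

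*Proof of Theorem 3.* The lower bound is the construction of [AFR]. Take the $x$ points of $\eta R$ and the $y$ points of $1+\eta R$ nearest to $0$, where $x+y=n$. They span $g(x,x)+g(y,y)+g(x,y)+g(y,x)+o(n^2)$ triangles, which is $(\gamma+o(1))n^2$ for the best ratio $y/x$.

For the upper bound, first let $X$ be structured. Form $\mu$ and $\nu$ as in Section 4, now using corners in place of polygons. Each pair marginal of $\nu$ is again at most $\mu\otimes\mu$. The residue classes of $\hat R$ modulo powers of $\eta$ form a binary tree. Let $x_w$ be the $\mu$-mass of the points whose first $\hat R$-coordinate lies in $w$.

We have $a_1-a_{-1}=\eta(a_0-a_{-1})$. So for $\nu$-almost every corner there is a unique node $w$ such that $a_{-1}$ and $a_1$ lie in different children of $w$, and $a_0$ lies in $w'$. Fix $w$ and one of the two orders of its children. Restrict $\nu$ accordingly, and push it forward to the first complex coordinates of $(\zeta a_{-1},-\eta a_0,a_1)$.

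These coordinates sum to zero. Their pair marginals are dominated by the pairwise products of three bounded, compactly supported densities of masses $x_{w0},x_{w'},x_{w1}$. By Proposition 5(a) for $m=3$, the restricted measure has mass at most $V_3(x_{w'},x_{w0},x_{w1})$. Lemma 8 now gives $I(X)\le(\gamma+o(1))|X|^2$.

For general $A$, apply Lemma 7. An orbit of the third kind with $y$ points carries at most $\sum_jn_jn_{j+1}=(n_0+n_2)(n_1+n_3)\le y^2/4$ corners that follow $\sigma$. Since $\gamma>1/4$, we get $I(A)\le(\gamma+\varepsilon+o(1))n^2$. ∎

## 7. Proof of Theorem 2(a)

For $x\in\mathbb C$, let $\deg_A(x)$ be the number of regular $m$-gons with one vertex at $x$ and the others in $A$. Adding or deleting one point of $A$ changes it by at most $m$. Suppose that $T(A)=(c+o(1))n^2$.

**Step 1: reduction to a structured set.** All but $o(n)$ points of $A$ have degree at least $cn/m$. Otherwise, deleting $\delta n$ points of smaller degree would leave $(c(1-\delta)-o(1))n^2$ or more polygons on $(1-\delta)n$ points, contradicting (6).

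By (5) with a small fixed $\varepsilon$, there is a structured $X_0\subset A$ with $|A\setminus X_0|<cn/m^2$. Each point of degree at least $cn/m$ then lies on a polygon whose other vertices are in $X_0$, so it belongs to $\eta X_0-\zeta X_0$. These points therefore form a structured set $X$ of size $n-o(n)$. Equality holds throughout (4) for its limit.

**Step 2: the limit density.** Equality in AM–GM gives $F(h_0)F(h_1)=F(h_1)F(h_2)$ almost everywhere. So $F\circ\rho_h=F$ almost everywhere, for almost every $h$ in $S=\{F>0\}$.

Let $U$ be the group of translations preserving $F$ almost everywhere. It is compact, because $F$ is nonzero and compactly supported. It is an $R$-module, because conjugation by $\rho_h$ multiplies translations by $-\zeta$. It contains $\eta(h-h')$ for almost all $h,h'\in S$, as this is the translation $\rho_h\rho_{h'}^{-1}$. So $U$ has positive measure.

Every compact subgroup of $H=\mathbb C^{s-1}\times\hat R^s\times R^{d-s}$ lies in $\hat R^s$. It follows that $s=1$ and that $U$ is an open ideal of $\hat R$. Up to a null set, $S=S_0\times\{y\}$, where $S_0\subset\hat R$ is a union of cosets of $U$ with $\eta(S_0-S_0)\subset U$. Since $R$ is a principal ideal domain, $\Gamma=S_0\cap R$ is similar to a nonempty union of cosets of $\eta R$ in $R$. These unions give exactly the $m$-grids.

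By Proposition 5(b), for almost every $h\in S$ we have $f(\cdot,h)=\beta(h)1_{z(h)+\mathcal E(h)}$. Moreover, for almost all $(h_0,h_1)\in S^2$,
$$\beta(h_1)=\beta(h_0),\qquad \mathcal E(h_1)=\xi\mathcal E(h_0),\qquad z(h_2)=\eta z(h_1)-\zeta z(h_0).$$
Thus $\beta$ and $\mathcal E$ are constant, and $\mathcal E=\xi\mathcal E$ is a disc. If $h_0,h_1$ are independent and uniform on $S$, then $h_2$ is also uniform on $S$. Hence $\operatorname{Var}z=(|\eta|^2+1)\operatorname{Var}z$, so $z$ is constant too.

The map $\phi$ is a similarity on $R\times\{y\}$. After deleting $o(n)$ points, we may therefore assume $X\subset\Gamma\cap D$ for a disc $D$ of radius $r\asymp\sqrt n$. Within $\Gamma\cap D$, the set $X$ is equidistributed with density $\beta\in(0,1]$, jointly at scale $r$ and in each fixed residue class.

**Step 3: $\beta=1$.** Let $X_t$ be the part of $X$ within distance $tr$ of the centre of $D$, and put $Y=X_{1/10}$. Fix a small $\delta>0$. Implied constants in this step do not depend on $\delta$.

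By equidistribution, $(c+o(1))n^2$ pairs $(a_0,a_1)\in X^2$ have their polygon inside $D$. Since $T(X)=(c+o(1))n^2$, all but $o(n^2)$ of these polygons lie in $X$. As $|q_j|\le2$, every pair in $Y\times X_\delta$ has its polygon inside $D$. So for all $a$ in some set $W\subset X_\delta$ of size $\gg\delta^2n$, the rotation $\rho_a$ maps all but $o(n)$ points of $Y$ into $X$. It moves the centre by at most $2\delta r$, so $|\rho_a(Y)\triangle Y|=O(\delta n)$. Comparing two such rotations gives
$$|(Y+\eta v)\triangle Y|=O(\delta n)\qquad(v\in W-W).$$

Let $K$ be a large integer independent of $\delta$. For $t\in R$ with $|t|\le\delta r/K$, the sets $W,W+t,\dots,W+Kt$ lie in a disc of radius $2\delta r$, so two of them meet. Hence $jt\in W-W$ for some $1\le j\le K$, and $|(Y+K!\,\eta t)\triangle Y|=O(\delta n)$.

By equidistribution, for each $x\in Y$ the proportion of these $t$ with $x+K!\,\eta t\in X$ is at most $\beta+o(1)$. Averaging over $t$ gives $1-\beta=O(\delta)$. So $\beta=1$, which proves Theorem 2(a). ∎

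## 8. Proof of Theorems 1 and 2(b)

Scale an $m$-grid $\Gamma$ to have one point per unit area. Since $\rho_a(b)=b+\eta(a-b)$, a polygon with two adjacent vertices in $\Gamma$ lies in $\Gamma$. We use van der Corput's classical lattice point estimate (see [Hu]) in the following form.

**(L)** A region of diameter $O(r)$, bounded by $O(1)$ circular arcs of radii $\asymp r$ and $O(1)$ segments of total length $t$, contains $\text{area}+O(r^{2/3}+t)$ points of $\Gamma$.

A *disc set* consists of the points of $\Gamma$ in an open disc, together with any subset of those on its boundary. Disc sets of every size exist about any centre. For a disc set $B$ with centre $z$ and radius $r$, (L) gives
$$|B|=\pi r^2+O(r^{2/3}),\qquad \deg_B(x)=\pi r^2\kappa(|x-z|/r)+O(r^{2/3})\quad(x\in\Gamma). \tag{10}$$
For $x\notin\Gamma$ we have $\deg_B(x)=0$. We also have
$$\sum_{x\in B}(x-z)=O(r^{5/3}). \tag{11}$$
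Indeed, for $|w|=3r$, applying (L) to level sets shows that $\sum_B|x-z-w|^2$ equals the corresponding integral up to $O(r^{8/3})$. Subtracting the same estimate for $-w$ gives (11).

**Lemma 9.** Every disc set $B$ of radius $r$ has $T(B)=c|B|^2+O(r^{5/3})$.

*Proof.* By (1) and (10), adding a boundary point increases both $T(B)$ and $c|B|^2$ by $2c\pi r^2+O(r^{2/3})$. Moving the centre along a segment of bounded length adds or deletes a boundary point $O(r)$ times. By periodicity, $T(B)-c|B|^2$ therefore varies by $O(r^{5/3})$ over all disc sets of radius $r$. It remains to bound its mean when the centre is uniform modulo the periods of $\Gamma$.

The mean of $|B|$ is $\pi r^2$, so by (10) the mean of $|B|^2$ is $\pi^2r^4+O(r^{4/3})$. The mean of $T(B)$ is the average, over $a\in\Gamma$ modulo periods, of
$$\sum_{b\in\Gamma}r^2\varphi\Big(\frac{b-a}r\Big),\qquad\text{where }\varphi(d)=\Big|\bigcap_j(\mathbb D+q_jd)\Big|\ \text{ and }\int\varphi=c\pi^2.$$
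With $s=|d|/|1-\zeta|$, polar coordinates give $\varphi(d)=0$ for $s\ge1$ and
$$\varphi(d)=m\int_0^{\pi/m}\Big(\sqrt{1-s^2\sin^2\alpha}-s\cos\alpha\Big)^2d\alpha\qquad(s\le1).$$
This is smooth in $s\in[0,1]$ and vanishes at $s=1$. So $\varphi$ is an integral of cones $(t-|d|)_+$, $t\le 2$, against a finite signed measure. The usual Bessel estimate gives $\hat\varphi(y)=O(|y|^{-5/2})$. By Poisson summation, the mean of $T(B)$ is $c\pi^2r^4+O(r^{3/2})$. ∎

Now let $A$ be an extremal set of size $n$. It suffices to find a disc set $B$ of size $n$, in a grid containing $A$, such that
$$|A\triangle B|=O(n^{1/3}),\qquad P_m(A)-P_m(B)=O(n^{2/3}). \tag{12}$$
Theorem 1 then follows from Lemma 9 and $T(B)=mP_m(B)+n$.

**Localization.** By Theorem 2(a), after a similarity $A$ differs in $o(n)$ points from a disc set of some grid $\Gamma$, with centre $z$ and radius $r_0=\sqrt{n/\pi}$. Uniformly in $x$, therefore, $\deg_A(x)=n\kappa(|x-z|/r_0)+o(n)$ on $\Gamma$, and $\deg_A(x)=o(n)$ off $\Gamma$.

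Extremality gives $\deg_A(x)\ge\deg_A(y)-m$ whenever $x\in A$ and $y\notin A$. Both $A\cap\Gamma$ and $\Gamma\setminus A$ contain points at distance $(1+o(1))r_0$ from $z$. So degrees are at least $(\kappa(1)-o(1))n$ on $A$ and at most $(\kappa(1)+o(1))n$ off $A$. Recall that $\kappa$ is nonincreasing and $\kappa'(1)<0<\kappa(1)$. It follows that $A\subset\Gamma$, and that $A$ contains all grid points within $(1-o(1))r_0$ of $z$ and none beyond $(1+o(1))r_0$.

Move the origin to the centroid of $A$. Let $B$ be a disc set of size $n$ centred at $0$, and let $r$ be its radius. Put $h=1_A-1_B$ and $W=A\triangle B$. Then $|x|=(1+o(1))r$ on $W$, and by (11),
$$\sum h(x)=0,\qquad\sum h(x)x=O(r^{5/3}). \tag{13}$$

Divide the plane into $M$ equal sectors at $0$, where $M$ is a large constant. Until $M$ is fixed, implied constants do not depend on it. Let $p_i^+$ and $p_i^-$ count the points of $A\setminus B$ and $B\setminus A$ in sector $i$, and put
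$$Q=M\sum_i\big((p_i^+)^2+(p_i^-)^2\big),\qquad\text{so that }|W|\le\sqrt{2Q}.$$
Summing over the vertex sets $\Pi$ of regular $m$-gons in $\Gamma$, we have
$$P_m(A)-P_m(B)=\sum_\Pi\ \sum_{\varnothing\ne J\subset\Pi}\ \prod_{x\in J}h(x)\prod_{x\in\Pi\setminus J}1_B(x).$$

**Terms with $|J|=1$.** By (1), (10) and (13), these sum to
$$\sum_xh(x)\deg_B(x)=-(2\sin\theta+o(1))\,r\sum_{x\in W}\big||x|-r\big|+O(r^{2/3}|W|).$$
Fix a sector and one of the sets $A\setminus B$, $B\setminus A$. If its $j$-th closest point to the circle is at distance $t$ from the circle, then (L) gives $j\le(1+o(1))2\pi rt/M+O(r^{2/3})$. Summing over all points yields
$$r\sum_{x\in W}\big||x|-r\big|\ge(1-o(1))\frac Q{4\pi}-O(Mr^{2/3}|W|).$$
So these terms contribute at most
$$-\Big(\frac{\sin\theta}{2\pi}-o(1)\Big)Q+O(Mr^{2/3}\sqrt Q). \tag{14}$$

**Terms with $|J|\ge2$.** Call $(x,y)\in W^2$ *exceptional* if $\arg(y/x)$ is within $4\pi/M$ of a multiple of $\theta$. Each sector forms exceptional pairs with only $O(1)$ sectors. So there are $O(Q/M)$ exceptional pairs, and each lies in $O(1)$ terms.

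In a nonzero term, all vertices have modulus at most $(1+o(1))r$, and those in $J$ have modulus $(1+o(1))r$. By (G1) and compactness, for large $n$ the set $J$ contains an exceptional pair unless it consists of two adjacent vertices. For a non-exceptional adjacent pair $(a_0,a_1)=(x,y)$, (G2) shows that the other vertices lie in $B$ exactly when $0<\arg(y/x)<\theta$.

Let $g$ be the function on $\mathbb R/2\pi\mathbb Z$ equal to $M(p_i^+-p_i^-)$ on the $i$-th arc. Moving $x$ and $y$ within their sectors affects the last condition only for exceptional pairs. Hence, up to $O(Q/M)$, the terms with $|J|\ge2$ sum to
$$\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^\theta g(\alpha)g(\alpha+\psi)\,d\psi\,d\alpha=\sum_{k\ne0}|\hat g(k)|^2\,\frac{\sin k\theta}{2\pi k}.$$
Here we used $\hat g(0)=0$. By (13), $|\hat g(\pm1)|=O(r^{2/3}+\sqrt Q/M)$. By Parseval's identity, $\sum|\hat g(k)|^2\le Q$. Finally, $|\sin k\theta|\le\sin\theta$ for our three values of $m$. So these terms contribute at most
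$$\Big(\frac{\sin\theta}{4\pi}+O(1/M)\Big)Q+O(r^{4/3}). \tag{15}$$

Fix $M$ large and add (14) and (15). For large $n$,
$$0\le P_m(A)-P_m(B)\le-\frac{\sin\theta}{8\pi}\,Q+O\big(r^{2/3}\sqrt Q+r^{4/3}\big).$$
Hence $Q=O(r^{4/3})$, which gives both parts of (12). This proves Theorems 1 and 2(b). ∎
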